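\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The logics of $\Sigma_1$-conservativity and faithful interpretability are not axiomatizable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PA}{\mathbf{PA}}
\newcommand{\ZF}{\mathbf{ZF}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\CL}{\mathbf{CL}}
\newcommand{\IL}{\mathbf{IL}}
\newcommand{\ILM}{\mathbf{ILM}}
\newcommand{\LS}{\mathbf{L}_{\Sigma}}
\newcommand{\TS}{\mathbf{TL}_{\Sigma}}
\newcommand{\LF}{\mathbf{L}_{\mathrm{F}}}
\newcommand{\TF}{\mathbf{TL}_{\mathrm{F}}}
\newcommand{\Prf}{\mathrm{Prf}}
\newcommand{\Wit}{\mathrm{Wit}}
\newcommand{\Tr}{\mathrm{Tr}}
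\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\RFN}{\mathrm{RFN}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\Stuck}{\mathrm{Stuck}}
\newcommand{\Next}{\mathrm{Next}}
\newcommand{\Tgt}{\mathrm{Tgt}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\gn}[1]{\ulcorner #1 \urcorner}

\begin{document}

\maketitle

\begin{abstract}
We study the propositional modal logics of $\Sigma_1$-conservativity and of faithful interpretability.
We prove that over Peano Arithmetic, and over each of its sound r.e.~extensions, both logics are $\Pi_2$-complete.
Hence neither has a recursive axiomatization.
We also prove that the corresponding logics of always true principles are $\Pi_3$-hard, and that all these logics depend on the underlying theory.
The results follow from a definability theorem, which says that every $\Pi_1$ sentence of arithmetic can be expressed by a propositional modal formula.
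\end{abstract}

\section{Introduction}

Solovay \cite{Sol76} showed that the modal principles of provability verifiable in Peano Arithmetic $\PA$ are the theorems of the decidable logic $\GL$, and that the always true principles also form a decidable logic.
His theorems have analogues for relative interpretability.
If $A \rhd B$ is read as ``$\PA + A$ interprets $\PA + B$'', then the verifiable principles are axiomatized by the decidable logic $\ILM$ (Berarducci \cite{Ber90}, Shavrukov \cite{Sha88}).
The same logic is obtained when $\rhd$ is read as $\Pi_1$-conservativity (H\'ajek and Montagna \cite{HajMon90}).
None of these logics changes when $\PA$ is replaced by a sound r.e.~extension.

For a class $\Gamma$ of sentences, one may read $A \rhd B$ as ``every $\Gamma$ theorem of $\PA + B$ is a theorem of $\PA + A$''.
Ignatiev \cite{Ign91} introduced a sublogic $\CL$ of the basic interpretability logic $\IL$, and axiomatized over $\CL$ the logics of $\Gamma$-conservativity for $\Gamma = \Pi_2$ and for $\Gamma = \Sigma_n, \Pi_n$ with $n \geq 3$.
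His results leave open the case $\Gamma = \Sigma_1$ (see also \cite{JapdeJ98}).
The modal side of such logics is well understood.
Kurahashi and Okawa \cite{KurOka21} treated twenty sublogics of $\IL$, including $\CL$, and showed that each is complete for a class of finite frames and is decidable.
One might therefore expect the logic of $\Sigma_1$-conservativity to be one more well-behaved extension of $\CL$.

The case $\Gamma = \Sigma_1$ matters for interpretability itself.
By Lindstr\"om's theorem \cite{Lin84a}, an extension $V$ of $\PA$ is faithfully interpretable in an extension $U$ exactly when $U$ proves all $\Pi_1$ theorems of $V$ and $V$ proves all $\Sigma_1$ theorems of $U$.
Thus the logic of faithful interpretability contains that of $\Sigma_1$-conservativity as a fragment.

In this paper, we show that neither logic can be axiomatized.

\begin{thm}\label{Main}
Let $T$ be a sound r.e.~extension of $\PA$, and read $\rhd$ either as $\Sigma_1$-conservativity or as faithful interpretability.
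\begin{enumerate}
\item The set of principles verifiable in $T$ is $\Pi_2$-complete.
\item The set of principles always true over $T$ is $\Pi_3$-hard. Its restriction to formulas in which every variable is in the scope of a modal operator is $\Pi_3$-complete.
\item There are a true sentence $\pi$ and a principle verifiable in $T$ which is not always true over any sound r.e.~theory containing $T + \pi$. For $T = \PA$, the sentence $\pi$ is provable in $\ZF$.
\end{enumerate}
\end{thm}

The closest earlier results concern languages with quantifiers.
Vardanyan \cite{Var86} proved that the predicate provability logic of $\PA$ is $\Pi_2$-complete, and Montagna \cite{Mon84} proved that predicate provability logic depends on the theory.
Shavrukov \cite{Sha93,Sha97} proved that the diagonalizable algebras of $\PA$ and $\ZF$ are not isomorphic, and that their first-order theories are undecidable.
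Theorem \ref{Main} shows that such phenomena already occur in the propositional language of $\IL$.

The proof has two parts.
First, we use statements of $\Sigma_1$-conservativity to compare the times at which $\Sigma_1$ sentences are witnessed.
These comparisons make any realization of a suitable formula carry out an infinite computation, in which errors may insert symbols.
Such computations suffice to check a $\Pi_1$ sentence.
This last idea comes from the theory of faulty machines (Mayr \cite{May03}, Ouaknine and Worrell \cite{OuaWor06}, Demri and Lazi\'c \cite{DemLaz09}).
Secondly, we diagonalize against realizations, using the fact that each of them has a standard G\"odel number.
Our fixed points are variants of those of Guaspari \cite{Gua79} and Lindstr\"om \cite{Lin84b}.

In Section \ref{Sec:Pre}, we define the logics and collect arithmetical tools.
Sections \ref{Sec:Run} and \ref{Sec:Clock} prepare a combinatorial and an arithmetical lemma.
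The definability theorem is proved in Section \ref{Sec:Def}.
We prove clauses 1 and 3 of Theorem \ref{Main} in Section \ref{Sec:Pi2}, and clause 2 in Section \ref{Sec:Pi3}.
Section \ref{Sec:CR} lists some problems.

\section{The logics of $\Sigma_1$-conservativity and faithful interpretability}\label{Sec:Pre}

Throughout the paper, $T$ is an r.e.~extension of $\PA$ in the language of arithmetic which is \textit{sound}, that is, has only true theorems.
We fix a primitive recursive proof predicate $\Prf_T(d, \varphi)$, built in the usual way from a numeration of $T$ that includes the axioms of $\PA$.
A proof is assumed to be larger than its conclusion.
The letters $U$ and $V$ denote finite extensions $T + \alpha$, which need not be sound.
A proof of $\varphi$ in $T + \alpha$ is a $T$-proof of $\alpha \to \varphi$.
We write $\Box_U$ for provability in $U$, and put
\[
\alpha \rhd_U \beta \ :\equiv\ \forall S \in \Sigma_1 \, \bigl( \Box_U(\beta \to S) \to \Box_U(\alpha \to S) \bigr).
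\]
We omit the subscript when $U = T$.
Then $\alpha \rhd_{T + \kappa} \beta$ is equivalent to $(\kappa \land \alpha) \rhd (\kappa \land \beta)$.

\subsection{The logics}

Modal formulas are built from variables, $\top$ and $\bot$ by the connectives, $\Box$ and $\rhd$.
As usual $\Diamond$ is $\neg \Box \neg$, and $\rhd$ binds weaker than $\land$ and $\lor$ but stronger than $\to$.

\begin{defn}
A \textit{realization} $*$ assigns arithmetical sentences to the variables.
It is extended to all formulas by commuting with the connectives and reading $\Box$ and $\rhd$ as above.
We define
\begin{itemize}
\item $\LS(T) := \{A : T \vdash A^*$ for all realizations $*\}$;
\item $\TS(T) := \{A : A^*$ is true for all realizations $*\}$.
\end{itemize}
The logics $\LF(T)$ and $\TF(T)$ are defined in the same way, with $\alpha \rhd \beta$ read as ``$T + \beta$ is faithfully interpretable in $T + \alpha$''.
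\end{defn}

We arithmetize faithful interpretability by Lindstr\"om's characterization quoted in the introduction (see also \cite[Chapter 6]{Lin97}), just as interpretability over $\PA$ may be arithmetized as $\Pi_1$-conservativity.
Any provably equivalent arithmetization gives the same logics.

\begin{prop}\label{Trans}
Let $A^{\mathrm{F}}$ result from $A$ by recursively replacing each $B \rhd C$ with $C \rhd (B \lor C)$.
Then $A \in \LS(T)$ if and only if $A^{\mathrm{F}} \in \LF(T)$, and $A \in \TS(T)$ if and only if $A^{\mathrm{F}} \in \TF(T)$.
\end{prop}
\begin{proof}
We reason in $\PA$.
Every theorem of $T + (\alpha \lor \beta)$ is a theorem of $T + \beta$.
So $T + \beta$ faithfully interprets $T + (\alpha \lor \beta)$ if and only if every $\Sigma_1$ theorem of $T + \beta$ follows from $\alpha \lor \beta$, that is, from $\alpha$.
\end{proof}

The sets $\LS(T)$ and $\LF(T)$ are $\Pi_2$.
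If all variables of $A$ are in the scope of modal operators, then $A^*$ is a Boolean combination of $\Pi_2$ sentences under both readings.
Hence the restrictions of $\TS(T)$ and $\TF(T)$ to such formulas are $\Pi_3$.
This gives the upper bounds in Theorem \ref{Main}.
By Proposition \ref{Trans}, it remains to deal with $\Sigma_1$-conservativity.

\subsection{Arithmetical tools}

We write $\Sigma_1$ sentences in the form $\exists x\, \delta(x)$ with $\delta \in \Delta_0$.
The primitive recursive relation $\Wit(w, S)$ says that $S$ has a witness $x \leq w$, and $\Tr(S)$ is $\exists w\, \Wit(w, S)$.
When a statement of the form ``there are $\vec{v}$ such that \dots'' is put into this form, we arrange that a witness bounds some such $\vec{v}$.
We omit dots over variables inside $\Box$ and inside G\"odel numbers.
Let $\RFN(U)$ be the sentence $\forall S \in \Sigma_1 (\Box_U S \to \Tr(S))$.

The primitive recursive relation $\Cl^U_\beta(t, w)$ says that $\Wit(w, S)$ holds for each $\Sigma_1$ sentence $S$ such that $\beta \to S$ has a $U$-proof $\leq t$.
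For every $t$, the theory $U$ can list the finitely many proofs $\leq t$, and it proves their conclusions.
Formalizing this gives the well-known principle of \textit{small reflection}:
\[
\PA \vdash \forall t\, \Box_U \bigl( \beta \to \exists w\, \Cl^U_\beta(t, w) \bigr).
\]
It also holds with parameters in $\beta$.
We use the same name for its variant concerning proofs $\leq t$ of sentences $\forall x (\beta(x) \to S(x))$ with $S(x) \in \Sigma_1$.

The next three lemmas are essentially known.
We include proofs because we need these formalized versions.
The first is a form of the Friedman--Goldfarb--Harrington theorem (see \cite{Vis05}).
By the fixed point theorem, choose a $\Pi_1$ formula $R_U(x)$ and a $\Sigma_1$ formula $R'_U(x)$ such that $\PA$ proves
\begin{align*}
R_U(x) &\leftrightarrow \forall d \, \bigl( \Prf_U(d, \gn{R_U(x)}) \to \Wit(d, x) \bigr), \\
R'_U(x) &\leftrightarrow \exists w \, \bigl( \Wit(w, x) \land \forall d < w \, \neg \Prf_U(d, \gn{R_U(x)}) \bigr).
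\end{align*}

\begin{lem}\label{FGH}
$\PA$ proves the following:
\begin{enumerate}
\item $R'_U(x) \to R_U(x)$, and $R_U(x) \land (\Tr(x) \lor \Box_U \bot) \to R'_U(x)$.
\item $\Diamond_U \top \to R_U(x)$.
\item $\Tr(x) \to \Box_U R'_U(x)$.
\item $\Diamond_U \top \land \Box_U R_U(x) \to \Tr(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
1. The first implication is immediate.
If $R_U(x)$ and $\Box_U \bot$ hold, then $R_U(x)$ has a proof, so $\Tr(x)$ holds.
If $R_U(x)$ and $\Tr(x)$ hold, then the least witness of $x$ witnesses $R'_U(x)$.

2. If $R_U(x)$ fails, then it has a proof, and so does its negation by $\Sigma_1$-completeness.

3. If $\Diamond_U \top$ holds, then $R'_U(x)$ is true by 1 and 2, and hence provable.
Otherwise everything is provable.

4. By 2, $R_U(x)$ holds. Apply it to its own proof.
\end{proof}

We shall use two modal formulas without variables:
\[
\rho :\equiv \Diamond \top \land (\top \rhd \Diamond \top), \qquad \eta :\equiv \rho \land (\top \rhd \rho).
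\]
We identify such formulas with their arithmetical readings.
The first clause of the next lemma is due to Smory\'nski \cite{Smo80}.

\begin{lem}\label{Smo}
$\PA$ proves the following:
\begin{enumerate}
\item $\rho \leftrightarrow \RFN(T)$.
\item $\eta \leftrightarrow \RFN(T + \rho)$.
\item $\rho \land \gamma \to \RFN(T + \gamma)$, for each $\Sigma_2$ sentence $\gamma$.
\end{enumerate}
In particular, $\rho$ and $\eta$ are true.
\end{lem}
\begin{proof}
1. Assume $\RFN(T)$. Then $\Diamond \top$ holds.
If $\Box(\Diamond \top \to S)$, then the $\Sigma_1$ sentence $\Box \bot \lor S$ is provable and hence true.
So $S$ is true, and therefore provable.
Conversely, assume $\rho$ and $\Box S$.
By Lemma \ref{FGH}.1 and \ref{FGH}.2, we have $\Box(\Diamond \top \to R'_T(\gn{S}))$.
Then $\Box R'_T(\gn{S})$ by $\top \rhd \Diamond \top$, and $S$ is true by Lemma \ref{FGH}.4.

2. Under $\RFN(T)$, a $\Sigma_1$ sentence is provable if and only if it is true.
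So this follows from 1.

3. Let $\gamma$ be $\exists y \forall z\, \delta(y, z)$, and let $y$ witness it.
If $\Box(\gamma \to S)$, then $S \lor \exists z\, \neg \delta(y, z)$ is provable, and so it is true by $\rho$.
Hence $S$ is true.
\end{proof}

\begin{lem}[cf.~Lindstr\"om \cite{Lin84b}]\label{Lin}
From a formula $\psi(y, k)$ we can compute a formula $\theta(y)$ such that $\PA$ proves, for all $y$:
\begin{enumerate}
\item $\forall k\, \Box_U(\theta(y) \to \psi(y, k))$.
\item If $S \in \Sigma_1$ and $\Box_U(\theta(y) \to S)$, then $\Box_U(\forall k < d\, \psi(y, k) \to S)$ for some $d$.
\end{enumerate}
In particular, $\forall k\, \Box_U \psi(y, k)$ implies $\top \rhd_U \theta(y)$.
If $\psi$ is $\Pi_1$, then so is $\theta$. If $\psi$ is $\Sigma_1$, then $\theta$ is $\Pi_2$.
\end{lem}
\begin{proof}
Let $\theta(y) \leftrightarrow \forall k\, (\exists w\, \Cl^U_{\theta(y)}(k, w) \to \psi(y, k))$.
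Clause 1 follows by small reflection.
For 2, let $d$ be a proof of $\theta(y) \to S$, and reason in $U$.
If $S$ is false, then $\exists w\, \Cl^U_{\theta(y)}(k, w)$ fails for all $k \geq d$.
So $\neg S$ and $\forall k < d\, \psi(y, k)$ together imply $\theta(y)$, and hence $S$.
\end{proof}

\begin{cor}\label{Rep}
For each $\Sigma_2$ sentence $\gamma$, there is a sentence $\theta$ such that $\PA$ proves $\neg(\top \rhd \theta) \to \gamma$ and $\rho \land \gamma \to \neg(\top \rhd \theta)$.
\end{cor}
\begin{proof}
Write $\neg \gamma$ as $\forall k\, \psi(k)$ with $\psi \in \Sigma_1$, and apply Lemma \ref{Lin} with $U = T$.
If $\neg \gamma$ holds, then each $\psi(k)$ is provable, so $\top \rhd \theta$.
If $\rho$ and $\top \rhd \theta$ hold, then each $\psi(k)$ is provable and hence true.
\end{proof}

\section{Computations with insertion errors}\label{Sec:Run}

In this section, we express a $\Pi_1$ sentence by the existence of an infinite word with monotone pointers.

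\begin{defn}
A \textit{system} consists of a finite set $\Lambda$ of \textit{colours}, a set $Z_0 \subseteq \Lambda$, and, for each $k \in \Lambda$, subsets $E(k)$, $O(k)$, $B(k)$ of $\Lambda \setminus \{k\}$ with $O(k) \cap B(k) = \emptyset$.
Let $\mathcal{F} := \{Z_0\} \cup \{B(k) : k \in \Lambda\}$.
A \textit{run} is a pair of functions $w : \omega \to \Lambda$ and $f : \omega \to \omega$ satisfying the following conditions for all $i$:
\begin{description}
\item [(R1)] $w(i + 1) \in E(w(i))$.
\item [(R2)] $i < f(i) \leq f(i + 1)$ and $w(f(i)) \in O(w(i))$.
\item [(R3)] If $i < j \leq f(i)$, then $w(j) \notin B(w(i))$.
\item [(R4)] For each $Z \in \mathcal{F}$, there are infinitely many $j$ with $w(j) \in Z$.
\end{description}
\end{defn}

\begin{prop}\label{Sys}
From a $\Pi_1$ sentence $\pi$ we can compute a system with the following properties:
\begin{enumerate}
\item For any formulas $w$ and $f$, $\PA$ proves that if $w$ and $f$ define a run, then $\pi$ holds.
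\item There are primitive recursive $w$ and $f$ for which $\PA$ proves {\rm (R1)--(R3)} and $\PA + \pi$ proves {\rm (R4)}.
\end{enumerate}
\end{prop}
\begin{proof}
Take a deterministic Turing machine on a one-way infinite tape which tests $0, 1, 2, \ldots$ for being counterexamples to $\pi$.
We arrange that it never moves off the left end, that it visits the $n$-th cell during the $n$-th test, and that its configuration stays fixed once a counterexample is found.
Then $\PA$ proves that $\pi$ holds if and only if the head visits every cell.

A configuration on $k \geq 1$ cells is written as a word of length $k$ in the usual way.
Let $I_k$ be the initial configuration on $k$ cells, and let $I_0$ be empty.
Let $\circ$ be a new symbol.
We consider non-empty words $u = x\, {\circ}^m$, where $x$ is a configuration or is empty.
We call $x$ the \textit{work part} of $u$, and its length $k$ the \textit{width} of $u$.
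Define
\[
F(x\, {\circ}^m) := \begin{cases}
x'\, {\circ}^{m+1} & \text{if $k \geq 1$ and one step leads to $x'$ within the $k$ cells}, \\
I_{k-1}\, {\circ}^{m+2} & \text{if $k \geq 1$ and the next step leaves the $k$ cells}, \\
I_{m+1} & \text{if $k = 0$}.
\end{cases}
\]
Then $|F(u)| = |u| + 1$.
Let $\dashv$ be an end marker.
Each clause of $F$ can be checked locally.
Hence there is a deterministic finite automaton, with initial state $s_0$, which reads pairs of letters and accepts exactly the pairs of words $(u{\dashv}, F(u))$.

The colours are the tuples $(r, b, s, x, y)$, where $r \in \mathbb{Z}/3$, $b \in \mathbb{Z}/2$, $s$ is a state and $(x, y)$ is a pair of letters with $y \neq {\dashv}$.
If $x = {\dashv}$, we require that reading $(x, y)$ in the state $s$ leads to acceptance.
For $k = (r, b, s, x, y)$, we define the following sets, where a dot stands for an arbitrary entry:
\begin{itemize}
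\item If $x \neq {\dashv}$, then $E(k)$ consists of the colours $(r, b + 1, s', \cdot, \cdot)$, where $s'$ is the state after reading $(x, y)$ in $s$.
If $x = {\dashv}$, it consists of the colours $(r + 1, 0, s_0, \cdot, \cdot)$.
\item $O(k)$ consists of the colours $(r + 1, b, \cdot, y, \cdot)$.
\item $B(k)$ consists of the colours $(r + 2, \cdot, \cdot, \cdot, \cdot)$.
\end{itemize}
Let $Z_0$ consist of the colours with $x = \circ$ and $y \neq \circ$.

1. We reason in $\PA$. Let $(w, f)$ be a run.
By (R4), the first component of $w(i)$ changes infinitely often.
So, by (R1), a final segment of $w$ splits into finite \textit{rows}, the $n$-th of which spells $(u_n{\dashv}, F(u_n))$ for some $u_n$.
A row contains a colour in $Z_0$ only if $u_n$ has width $0$.
Thus infinitely many $u_n$ have width $0$.

By (R2) and (R3), $f$ maps each row into the next one.
It is strictly increasing on a row, because it is monotone and preserves the alternating component $b$.
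By the definition of $O(k)$, it follows that $F(u_n)$ is a subsequence of $u_{n+1}$.
In particular $|u_n| \geq n$, and the work part of $F(u_n)$ is a subsequence of the work part of $u_{n+1}$.

Suppose that $\pi$ fails.
Then for some $K \geq 1$, the computation from $I_K$ never leaves the $K$ cells.
Take $n_0 \geq K$ and $n_1 > n_0$ such that $u_{n_0}$ and $u_{n_1}$ have width $0$.
Then $u_{n_0+1}$ has width greater than $K$.
Let $n < n_1$ be the last index such that $u_n$ has width greater than $K$.
The width of $F(u_n)$ is at least $K$, and that of $u_{n+1}$ is at most $K$.
Hence the second clause of $F$ applies to $u_n$, and the work part of $u_{n+1}$ is exactly $I_K$.
Up to the index $n_1$, the width does not exceed $K$, so no symbol can be inserted into a work part of length $K$.
By induction, the work parts of $u_{n+1}, \ldots, u_{n_1}$ are the successive configurations of the computation from $I_K$.
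Then $u_{n_1}$ has width $K$, a contradiction.

2. Let $u_n := F^n(\circ)$, and let $w$ consist of the rows spelling $(u_n{\dashv}, u_{n+1})$ for $n = 0, 1, \ldots$.
Let $f$ map the $j$-th position of each row to the $j$-th position of the next row.
Then (R1)--(R3) hold, and each $B(k)$ is visited infinitely often.
If $\pi$ holds, then the computation from each $I_k$ with $k \geq 1$ leaves the $k$ cells.
So the width returns to $0$ infinitely often, and each time the row contains a colour in $Z_0$.
\end{proof}

\section{A clock with deadlines}\label{Sec:Clock}

In this section, we construct sentences that will realize the pointers of a run.
Fix $U$, and fix primitive recursive functions $f_0$ and $f_1$ for which $\PA$ proves $i < f_c(i) \leq f_c(i + 1)$.

Using the fixed point theorem, we define formulas $P_0(x)$, $P_1(x)$ together with a primitive recursive function $\st(t)$, the \textit{stage} at time $t$.
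A \textit{request} is a triple $(c, d, S)$ such that $c \in \{0, 1\}$, $S(x)$ is a $\Sigma_1$ formula, and $d$ is a $U$-proof of $\forall x (P_c(x) \to S(x))$.
It is \textit{due at} $j$ if $f_c(\st(d)) \leq j$.
\begin{itemize}
\item $\st(0) := 0$.
\item Suppose $\st(t) = j$. If $\Wit(t, \gn{S(j)})$ holds for every request $(c, d, S)$ with $d \leq t$ that is due at $j$, then $\st(t + 1) := j + 1$. Otherwise $\st(t + 1) := j$.
\item $\Reach(j) :\equiv \exists t\, (\st(t) = j)$, and $\Stuck(j) :\equiv \Reach(j) \land \neg \Reach(j + 1)$.
\item $P_c(j)$ holds if and only if $\Reach(j)$ holds and some request $(c, d, S)$ is due at $j$ with $S(j)$ false.
\end{itemize}
If a request $(c, d, S)$ is due at $j$, then $\st(d) < j$.
So all requests due at $j$ have appeared by the time stage $j$ begins.

\begin{lem}\label{Clock}
$\PA$ proves the following:
\begin{enumerate}
\item If $(c, d, S)$ is due at $j$ and $\Reach(j + 1)$ holds, then $S(j)$ is true. In particular, $P_c(j) \to \Stuck(j)$.
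\item $\Reach(i) \to \Box_U \forall x\, (P_c(x) \to x \geq f_c(i))$.
\item If $\Stuck(i)$, $j = f_c(i)$, $S \in \Sigma_1$ and $\Box_U(P_c(j) \to S)$, then $\Box(\Reach(j + 1) \to S)$.
\item $\RFN(U) \to \forall j\, \Reach(j)$.
\end{enumerate}
\end{lem}
\begin{proof}
1. This is immediate from the definition of $\st$.

2. Let $\st(t) = i$, and reason in $U$.
Suppose that $P_c(x)$ is witnessed by the request $(c, d, S)$.
If $d \leq t$, then $S(x)$ is true by small reflection, a contradiction.
So $d > t$, and $x \geq f_c(\st(d)) \geq f_c(i)$.

3. There is a $U$-proof $d$ of $\forall x (P_c(x) \to x \neq j \lor S)$.
Since $\Stuck(i)$ holds, $\st(d) \leq i$.
Thus $d$ gives a request due at $j$, and $T$ proves this fact by $\Sigma_1$-completeness.
Now apply 1 inside $T$.

4. We use induction on $j$.
Suppose $\Reach(j)$, and let $(c, d, S)$ be due at $j$.
By $\Sigma_1$-completeness, $U$ proves both facts, so it proves $\neg S(j) \to P_c(j)$.
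By $d$, it also proves $P_c(j) \to S(j)$.
Hence $U$ proves $S(j)$, and $S(j)$ is true.
The finitely many sentences $S(j)$ of this kind have a common bound on their witnesses.
Therefore stage $j + 1$ is reached.
\end{proof}

\section{Modal definability of $\Pi_1$ sentences}\label{Sec:Def}

In this section, we prove the theorem on which all our results depend.

\begin{thm}\label{Def}
From a $\Pi_1$ sentence $\pi$ we can compute a modal formula $\Phi_\pi$, independent of $T$, with the following properties:
\begin{enumerate}
\item $\PA \vdash \Phi_\pi^* \to \pi$ for every realization $*$.
\item $\PA \vdash \eta \land \pi \to \Phi_\pi^*$ for some realization $*$.
\end{enumerate}
\end{thm}

Fix the system given for $\pi$ by Proposition \ref{Sys}.
We use a variable $p$ and a variable $q_k$ for each colour $k$.
Put
\[
C_k :\equiv \neg(\top \rhd q_k), \qquad C_Z :\equiv \bigvee_{k \in Z} C_k, \qquad N(k) := \Lambda \setminus (E(k) \cup \{k\}).
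\]
Let $\Psi$ be the conjunction of the following formulas, for all colours $k \neq l$:
\begin{description}
\item [(M1)] $\neg(C_k \land C_l)$;
\item [(M2)] $C_k \to C_{N(k)} \rhd (\rho \land C_{E(k)})$;
\item [(M3)] $C_k \to (p \lor C_{B(k)}) \rhd (p \land \rho \land C_{O(k)})$.
\end{description}
We define
\[
\Phi_\pi :\equiv \rho \land \Box \Psi \land \bigwedge_{Z \in \mathcal{F}} \top \rhd (\rho \land C_Z).
\]
Informally, (M2) says that after the colour $k$, an allowed colour is met before any forbidden one.
Similarly, (M3) says that $p$ is first met at a colour in $O(k)$, and before any colour in $B(k)$.

\subsection{From a realization to a run}

We prove Theorem \ref{Def}.1.
Fix a realization, and omit $*$ from the notation.
Each $C_k$ is a $\Sigma_2$ sentence, say $\exists y \forall z\, \delta_k(y, z)$.
Order the pairs $(y, k)$ first by $y$ and then by $k$.
Let $\col(t)$ be the colour in the least pair $(y, k)$ with $y \leq t$ and $\forall z \leq t\, \delta_k(y, z)$, or a fixed colour if there is no such pair.
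Then $\col$ is primitive recursive.
Moreover, $\PA$ proves that if $C_k$ holds and all other $C_l$ fail, then $\col(t) = k$ for all sufficiently large $t$.

By the fixed point theorem, we define a primitive recursive notion of \textit{$k$-block} together with two $\Sigma_1$ formulas:
\begin{itemize}
\item $\Next_k(u)$ says that for some $l \in E(k)$, there is an $l$-block $[v, v']$ with $v > u$.
\item $\Tgt_k(u)$ says that for some $l \in O(k)$, there is an $l$-block $[v, v']$ with $v > u$ and $\Cl^T_p(u, v)$.
\end{itemize}
A non-empty interval $[u, u']$ is a $k$-block if the following conditions hold:
\begin{description}
\item [(B1)] $\col(t) = k$ for all $t \in [u, u']$.
\item [(B2)] $\Cl^T_{C_k}(u, u')$.
\item [(B3)] Each of the following sentences has a $T$-proof $\leq u'$:
\[
C_l \to \Next_k(u) \ \ (l \in N(k)), \qquad C_l \to \Tgt_k(u) \ \ (l \in B(k)), \qquad p \to \Tgt_k(u).
\]
\end{description}
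By (B1), blocks of different colours are disjoint.
Let $\Theta$ be the conjunction, over all $k$, of the sentences
\[
\rho \land C_k \to \text{``there are $k$-blocks with arbitrarily large left ends''}.
\]

\begin{lem}\label{Loeb}
$\PA \vdash \Box \Psi \to \Box \Theta$.
\end{lem}
\begin{proof}
By L\"ob's theorem, it suffices to show $\PA \vdash \Psi \land \Box \Theta \to \Theta$.
Assume $\Psi$, $\Box \Theta$ and $\rho \land C_k$.
By (M1), we have $\col(t) = k$ for all $t \geq u$ whenever $u$ is large enough.
Fix any such $u$.
We show that $[u, u']$ is a $k$-block for all sufficiently large $u'$.

Condition (B1) is clear.
By Lemma \ref{Smo}.3, all $\Sigma_1$ theorems of $T + C_k$ are true, so (B2) holds for large $u'$.
From $\Box \Theta$ we obtain
\[
\Box(\rho \land C_{E(k)} \to \Next_k(u)).
\]
From $\Box \Theta$ and the instance $\Box(p \to \exists v\, \Cl^T_p(u, v))$ of small reflection, we obtain
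\[
\Box(p \land \rho \land C_{O(k)} \to \Tgt_k(u)).
\]
By (M2) and (M3), all sentences in (B3) are therefore provable.
So (B3) holds for large $u'$.
\end{proof}

Now we reason in $\PA + \Phi_\pi$.
Let $Z \in \mathcal{F}$, and let $x$ be any number.
Consider the $\Sigma_1$ sentence saying that some block with colour in $Z$ starts above $x$.
By Lemma \ref{Loeb}, it is a theorem of $T + \rho + C_Z$.
By $\top \rhd (\rho \land C_Z)$ it is a theorem of $T$, and by $\rho$ it is true.
Thus blocks with colour in $Z$ occur arbitrarily late.

Let $u_0$ be the least left end of a block.
Let $u_{i+1}$ be the least left end greater than $u_i$ of a block whose colour is not $\col(u_i)$.
It exists because $B(k) \in \mathcal{F}$ and $k \notin B(k)$.
Put $w(i) := \col(u_i)$, and let $u'_i$ be least such that $[u_i, u'_i]$ is a block.
Then $u'_i < u_{i+1}$.
The \textit{index} of a block $[v, v']$ is the $i$ with $u_i \leq v < u_{i+1}$.
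A block of index $i$ has colour $w(i)$.
Hence $w$ satisfies (R4).

We use the following two observations, for $i < j$.
\begin{enumerate}
\item[(a)] If $S \in \Sigma_1$ and $C_{w(j)} \to S$ has a proof $\leq u'_i$, then $S$ has a witness $\leq u'_j$.
This is (B2) for $[u_j, u'_j]$.
\item[(b)] A block which ends at or before $u'_j$ and whose colour is not $w(j)$ has index less than $j$.
This is because it is disjoint from $[u_j, u'_j]$.
\end{enumerate}
Fix $i$, and put $k := w(i)$.

(R1): Suppose $w(i + 1) \notin E(k)$. Then $w(i + 1) \in N(k)$.
By (B3) and (a), some block with colour in $E(k)$ starts after $u_i$ and ends at or before $u'_{i+1}$.
By (b), its index is $i$.
So its colour is $k$, which contradicts $k \notin E(k)$.

(R3): Let $j > i$ be any number with $w(j) \in B(k)$.
Such numbers exist by (R4).
By (B3) and (a), $\Tgt_k(u_i)$ has a witness $\leq u'_j$.
Among the blocks $[v, v']$ that verify $\Tgt_k(u_i)$, choose the one with least $v'$, and then least $v$.
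Define $f(i)$ to be its index.
This choice does not depend on $j$, and $v' \leq u'_j$.
Since $O(k) \cap B(k) = \emptyset$, (b) gives $f(i) < j$.

(R2): We have $w(f(i)) \in O(k)$ by the choice of $[v, v']$.
Since $v > u_i$ and $k \notin O(k)$, we have $f(i) > i$.
Let $[\hat{v}, \hat{v}']$ be the block chosen for $i + 1$.
Then $\Cl^T_p(u_{i+1}, \hat{v})$ holds.
By (B3), the sentence $p \to \Tgt_k(u_i)$ has a proof $\leq u'_i < u_{i+1}$.
So $\Tgt_k(u_i)$ has a witness $\leq \hat{v}$.
By minimality $v' \leq \hat{v}$, and therefore $f(i) \leq f(i + 1)$.

Thus $(w, f)$ is a run, and $\pi$ holds by Proposition \ref{Sys}.1.
This proves Theorem \ref{Def}.1.

\subsection{From a run to a realization}

We prove Theorem \ref{Def}.2.
Let $w$ and $f$ now be the primitive recursive functions of Proposition \ref{Sys}.2.
Take the clock of Section \ref{Sec:Clock} for
\[
U := T + \rho, \qquad f_0(i) := i + 1, \qquad f_1 := f.
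\]
Let $\gamma_k$ be the $\Sigma_2$ sentence $\exists j\, (\Stuck(j) \land w(j) = k)$.
By Corollary \ref{Rep}, we can choose $q_k^*$ so that $\PA$ proves
\[
C_k^* \to \gamma_k \qquad \text{and} \qquad \rho \land \gamma_k \to C_k^*.
\]
Put $p^* :\equiv \rho \land \exists x\, P_1(x)$.
Again we omit $*$.
By Lemma \ref{Clock}.1, for each $c$ and $k$,
\begin{equation}\label{PC}
\PA \vdash \rho \land P_c(j) \land w(j) = k \to C_k.
\end{equation}

\begin{lem}\label{Psi}
$\PA \vdash \Psi$.
\end{lem}
\begin{proof}
We reason in $\PA$.
At most one $j$ satisfies $\Stuck(j)$, so (M1) holds.
Suppose $C_k$.
Then $\Stuck(i)$ holds for some $i$ with $w(i) = k$, and $\Reach(i)$ is provable.
Let $S$ be a $\Sigma_1$ sentence.

(M2): Suppose $\Box(\rho \land C_{E(k)} \to S)$.
By (R1) and (\ref{PC}), we have $\Box_U(P_0(i + 1) \to S)$.
By Lemma \ref{Clock}.3, we get $\Box(\Reach(i + 2) \to S)$.
Neither $w(i)$ nor $w(i + 1)$ is in $N(k)$, so $\Box(C_{N(k)} \to \Reach(i + 2))$.
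Therefore $\Box(C_{N(k)} \to S)$.

(M3): Suppose $\Box(p \land \rho \land C_{O(k)} \to S)$, and put $j := f(i)$.
By (R2) and (\ref{PC}), we have $\Box_U(P_1(j) \to S)$.
By Lemma \ref{Clock}.3, we get $\Box(\Reach(j + 1) \to S)$.
By Lemma \ref{Clock}.2,
\[
\Box_U \bigl( \exists x\, P_1(x) \to P_1(j) \lor \Reach(j + 1) \bigr).
\]
Hence $\Box(p \to S)$.
By (R3) and $k \notin B(k)$, none of $w(i), \ldots, w(j)$ is in $B(k)$.
So $\Box(C_{B(k)} \to \Reach(j + 1))$, and therefore $\Box(C_{B(k)} \to S)$.
\end{proof}

Finally, we reason in $\PA + \eta + \pi$.
We have $\rho$, and we have $\Box \Psi$ by Lemma \ref{Psi}.
Let $Z \in \mathcal{F}$, and suppose $\Box(\rho \land C_Z \to S)$ with $S \in \Sigma_1$.
By (\ref{PC}), there is a $U$-proof $d$ of
\[
\forall x\, (P_0(x) \to w(x) \notin Z \lor S).
\]
By (R4), there is $j > \st(d)$ with $w(j) \in Z$.
The request given by $d$ is due at $j$.
By Lemmas \ref{Smo}.2 and \ref{Clock}.4, stage $j + 1$ is reached.
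So $S$ is true by Lemma \ref{Clock}.1, and hence provable.
This shows $\top \rhd (\rho \land C_Z)$, and completes the proof of Theorem \ref{Def}.

\section{The verifiable principles}\label{Sec:Pi2}

In this section, let $V := T + \eta$.
This theory is sound.
It proves $\RFN(T)$, so
\begin{equation}\label{BoxS}
V \vdash \sigma \leftrightarrow \Box \sigma \quad \text{for every $\Sigma_1$ sentence $\sigma$}.
\end{equation}

The set of sentences that are $\Pi_1$-conservative over $V$ is known to be $\Pi_2$-complete (see \cite[Chapter 7]{Lin97}).
We need a refinement of this fact, in which each instance of conservativity is provable in $\PA$.

\begin{lem}\label{Diag}
From a $\Pi_2$ sentence $\tau$ we can compute a $\Pi_1$ sentence $\xi$ with the following properties:
\begin{enumerate}
\item If $\tau$ is true, then $\PA \vdash \Box_V(\sigma \to \xi) \to \Box_V \neg \sigma$ for every $\Sigma_1$ sentence $\sigma$.
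\item If $\tau$ is false, then there is a $\Sigma_1$ sentence $\sigma$ with $V \vdash \sigma \to \xi$ and $V \nvdash \neg \sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\tau$ be $\forall n \exists m\, \delta(n, m)$, and let $\Ver(s)$ be the $\Sigma_1$ formula $\forall n \leq s\, \exists m\, \delta(n, m)$.
Below, $s$ ranges over codes of $\Sigma_1$ sentences.
By the fixed point theorem, choose a $\Pi_1$ sentence $\xi$ and a $\Sigma_1$ formula $S(k)$ such that $\PA$ proves
\begin{align*}
S(k) &\leftrightarrow \exists s\, \exists d \geq k\, \bigl( \Ver(s) \land \text{$d$ is the least $V$-proof of $s \to \xi$} \bigr), \\
\neg \xi &\leftrightarrow \exists s\, \exists d\, \bigl( \Tr(s) \land \Prf_V(d, s \to \xi) \land \forall k \leq d\ R'_V(\gn{S(k)}) \bigr).
\end{align*}

1. Suppose that $\tau$ is true, and fix $\sigma$.
Then $\Ver(\gn{\sigma})$ is a true $\Sigma_1$ sentence, so $\PA$ proves it.
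Reason in $\PA$, and let $d$ be the least $V$-proof of $\sigma \to \xi$.
Then $S(k)$ holds for all $k \leq d$.
By Lemma \ref{FGH}.3, $V$ proves $\forall k \leq d\ R'_V(\gn{S(k)})$.
It also proves that $d$ is a proof of $\sigma \to \xi$.
Hence $V$ proves $\sigma \to \neg \xi$, and so it proves $\neg \sigma$.

2. Suppose that $\tau$ is false.
Then only finitely many $s$ satisfy $\Ver(s)$, so $S(k)$ is false for some $k$.
Let $\sigma :\equiv \neg R_V(\gn{S(k)})$.
By Lemma \ref{FGH}.4, $V \nvdash \neg \sigma$.
Reason in $V$, and suppose that $s$ and $d$ witness $\neg \xi$.
If $d \leq k$, then $s \to \xi$ is one of finitely many actual theorems of $V$, and so $\xi$ holds, a contradiction.
Thus $d > k$.
Then $R'_V(\gn{S(k)})$ holds, and $\sigma$ fails by Lemma \ref{FGH}.1.
This shows $V \vdash \sigma \to \xi$.
\end{proof}

\begin{thm}\label{Pi2}
From a $\Pi_2$ sentence $\tau$ we can compute a modal formula $A_\tau$ such that the following are equivalent:
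\begin{enumerate}
\item $\tau$ is true.
\item $A_\tau \in \LS(T)$.
\item $A_\tau \in \TS(T)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\xi$ be as in Lemma \ref{Diag}, and let $q$ be a variable not in $\Phi_\xi$.
Define
\[
A_\tau :\equiv \Box(\eta \land \Box q \to \Phi_\xi) \to \Box(\eta \to \neg \Box q).
\]

$(1 \Rightarrow 2)$:
Let $*$ be any realization, and let $\sigma$ be the $\Sigma_1$ sentence $(\Box q)^*$.
By Theorem \ref{Def}.1, the antecedent of $A_\tau^*$ implies $\Box_V(\sigma \to \xi)$ in $\PA$.
By Lemma \ref{Diag}.1, it implies $\Box_V \neg \sigma$, which is the consequent.

$(2 \Rightarrow 3)$: This is because $T$ is sound.

$(3 \Rightarrow 1)$:
Suppose that $\tau$ is false, and take $\sigma$ from Lemma \ref{Diag}.2.
Realize the variables of $\Phi_\xi$ as in Theorem \ref{Def}.2, and put $q^* :\equiv \sigma$.
By (\ref{BoxS}), we have $V \vdash \Box \sigma \to \Phi_\xi^*$ and $V \nvdash \neg \Box \sigma$.
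Thus $A_\tau^*$ is false.
\end{proof}

Together with Proposition \ref{Trans}, this gives Theorem \ref{Main}.1.

\begin{cor}
The logics $\LS(T)$ and $\LF(T)$ are $\Pi_2$-complete.
No set between $\LS(T)$ and $\TS(T)$, or between $\LF(T)$ and $\TF(T)$, is r.e.~or co-r.e.
\end{cor}

Next, we prove Theorem \ref{Main}.3.
The proof uses the fact that $\Phi_\pi$ does not depend on the theory.

\begin{thm}\label{Dep}
Let $\pi$ be the consistency statement of $V = T + \eta$, and let $T'$ be any sound r.e.~extension of $\PA$ that proves $\pi$.
Then $\LS(T) \nsubseteq \TS(T')$ and $\LF(T) \nsubseteq \TF(T')$.
\end{thm}
\begin{proof}
Let $A :\equiv \Box(\eta \to \Phi_\pi) \to \Box \neg \eta$.
First read $A$ over $T$.
By Theorem \ref{Def}.1, its antecedent provably implies $\Box_V \Diamond_V \top$.
By the formalized second incompleteness theorem, this implies $\Box_V \bot$.
Hence $A \in \LS(T)$.

Now read $A$ over $T'$, with the realization given by Theorem \ref{Def}.2 for $T'$.
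The antecedent is true because $T' \vdash \pi$.
The consequent is false because $T'$ is sound and its own sentence $\eta$ is true.
Hence $A \notin \TS(T')$.
The second assertion follows from Proposition \ref{Trans}.
\end{proof}

For $T = \PA$, the theory $\ZF$ proves that $V$ holds in the natural numbers, and so it proves $\pi$.
Thus, if the arithmetical part of $\ZF$ is sound, it does not have the same logic of faithful interpretability as $\PA$.
Iterating Theorem \ref{Dep} gives infinitely many sound finite extensions of $\PA$ whose logics are pairwise different.

\section{The always true principles}\label{Sec:Pi3}

In this section, we extend Theorem \ref{Def} to $\Sigma_2$ sentences and prove Theorem \ref{Main}.2.

\begin{defn}
Let $\kappa$ be a modal formula without variables.
A modal formula $\Phi$ \textit{defines} a sentence $\alpha$ \textit{over} $\kappa$ if $\PA \vdash \kappa \land \Phi^* \to \alpha$ for every realization $*$, and $\PA \vdash \kappa \land \alpha \to \Phi^*$ for some realization $*$.
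\end{defn}

Put $\eta_1 :\equiv \eta \land \Diamond \eta$ and $\eta_2 :\equiv \eta_1 \land \Diamond \eta_1$.
Both are true.
For $i = 1, 2$, put
\[
\kappa_i :\equiv \eta_i \land \Box \neg \eta_i, \qquad U_i := T + \kappa_i.
\]
By L\"ob's theorem, $\PA \vdash \Diamond \eta_i \to \Diamond \kappa_i$.
In particular, $U_i$ is consistent.
Also $U_i \vdash \Box_{U_i} \bot$, so Lemma \ref{FGH}.1 gives
\begin{equation}\label{RR}
U_i \vdash R_{U_i}(x) \leftrightarrow R'_{U_i}(x).
\end{equation}

\begin{lem}\label{Def2}
From a $\Sigma_1$ sentence we can compute a formula defining it over $\eta_1$.
From a $\Sigma_2$ sentence we can compute a formula defining it over $\eta_2$.
\end{lem}
\begin{proof}
Let $\sigma$ be $\Sigma_1$, let $V := T + \eta$, and let $\pi :\equiv R_V(\gn{\sigma})$.
By Lemma \ref{FGH}, $\PA + \eta_1$ proves $\sigma \leftrightarrow \Box_V \pi$.
So, by Theorem \ref{Def}, the formula $\Box(\eta \to \Phi_\pi)$ defines $\sigma$ over $\eta_1$.

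Let $\gamma$ be $\neg \forall k\, S(k)$ with $S \in \Sigma_1$.
Apply Lemma \ref{Lin} to $U_1$ and $\psi(k) :\equiv R_{U_1}(\gn{S(k)})$, and call the resulting $\Pi_1$ sentence $g$.
We claim that
\[
\PA + \eta_2 \vdash \neg \gamma \leftrightarrow \top \rhd_{U_1} g.
\]
If $\neg \gamma$ holds, then $U_1$ proves each $\psi(k)$ by Lemma \ref{FGH}.3, and so $\top \rhd_{U_1} g$.
Conversely, suppose $\top \rhd_{U_1} g$.
By (\ref{RR}), $U_1 + g$ proves each $\Sigma_1$ sentence $R'_{U_1}(\gn{S(k)})$, so $U_1$ does.
Since $\eta_2$ implies that $U_1$ is consistent, each $S(k)$ is true by Lemma \ref{FGH}.4.

Let $\Phi$ define the $\Sigma_1$ sentence $\neg g$ over $\eta_1$.
Then $U_1 \vdash g \to \neg \Phi^*$ for every $*$, and $U_1 \vdash g \leftrightarrow \neg \Phi^*$ for some $*$.
Hence $\top \rhd_{U_1} g$ provably implies $\top \rhd_{U_1} \neg \Phi^*$ for every $*$, and is provably equivalent to it for some $*$.
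Therefore $\neg(\kappa_1 \rhd (\kappa_1 \land \neg \Phi))$ defines $\gamma$ over $\eta_2$.
\end{proof}

\begin{thm}\label{Pi3}
From a $\Sigma_3$ sentence $\chi$ we can compute a modal formula $A$, all of whose variables are in the scope of modal operators, such that the following are equivalent:
\begin{enumerate}
\item $\chi$ is true.
\item $A^*$ is true for some realization $*$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $U$ for $U_2$.
Let $\chi$ be $\exists m \forall k\, S_0(m, k)$ with $S_0 \in \Sigma_1$, and let $S(n, k)$ be the $\Sigma_1$ formula $\exists m \leq n\, \forall k' \leq k\, S_0(m, k')$.
Then $\chi$ is true if and only if $\forall k\, S(n, k)$ is true for some $n$, and in that case it is true for all larger $n$.

We apply Lemma \ref{Lin} to $U$ twice.
First, we obtain a $\Pi_1$ formula $g(y)$ from
\[
\psi(y, j) :\equiv \forall n, k \leq j\, \bigl( y \leq n \to R_U(\gn{S(n, k)}) \bigr).
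\]
Secondly, we obtain a $\Pi_2$ sentence $\theta$ from the $\Sigma_1$ formula $\neg g(j)$.
Let $\Phi$ define $\neg \theta$ over $\eta_2$, and let $q$ be a new variable.
Put
\[
A :\equiv \Box(\kappa_2 \land \Diamond q \to \Phi) \land \bigl( \kappa_2 \rhd (\kappa_2 \land \Diamond q) \bigr).
\]

$(1 \Rightarrow 2)$:
Choose $m$ such that $S(n, k)$ is true for all $n \geq m$ and all $k$.
By Lemma \ref{FGH}.3, $U$ proves $\psi(m, j)$ for each $j$.
So $\top \rhd_U g(m)$ is true.
Also $U \vdash \theta \to \neg g(m)$.
Realize the variables of $\Phi$ so that $U \vdash \neg \theta \to \Phi^*$, and put $q^* :\equiv g(m)$.
By (\ref{BoxS}), $U \vdash \Diamond g(m) \leftrightarrow g(m)$.
Hence both conjuncts of $A^*$ are true.

$(2 \Rightarrow 1)$:
Suppose that $A^*$ is true, and let $h$ be the $\Pi_1$ sentence $(\Diamond q)^*$.
By the first conjunct, $U \vdash \theta \to \neg h$.
By Lemma \ref{Lin}.2, there is a number $d$ such that
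\[
U \vdash h \to \exists j < d\ g(j).
\]
Let $k$ be arbitrary.
For each $j < d$, the theory $U + g(j)$ proves $\psi(j, \max(d, k))$, and hence $R_U(\gn{S(d, k)})$.
By (\ref{RR}), $U + h$ proves the $\Sigma_1$ sentence $R'_U(\gn{S(d, k)})$.
By the second conjunct, $U$ proves it.
Since $U$ is consistent, $S(d, k)$ is true by Lemma \ref{FGH}.4.
Therefore $\chi$ is true.
\end{proof}

Thus $\chi$ is false if and only if $\neg A \in \TS(T)$.
With Proposition \ref{Trans}, this proves Theorem \ref{Main}.2.

\section{Concluding remarks}\label{Sec:CR}

The logic $\LS(\PA)$ is an arithmetically defined extension of $\CL$ to which the usual methods cannot apply.
It has no r.e.~axiomatization.
It is not the logic of any r.e.~class of finite frames of the kinds studied in \cite{KurOka21} either, since such a logic is co-r.e.
The formulas $A_\tau$ of Theorem \ref{Pi2} have modal depth five, so both conclusions already hold for formulas of that depth.

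Our upper bound for the always true principles covers only formulas in which all variables are in the scope of modal operators.

\begin{prob}
Are the full logics $\TS(\PA)$ and $\TF(\PA)$ $\Pi_3$-complete?
\end{prob}

Theorem \ref{Dep} separates two theories only when one is considerably stronger than the other.

\begin{prob}
Do $\PA$ and $\PA + \mathrm{Con}(\PA)$ have the same logic of faithful interpretability?
\end{prob}

Finally, our proofs depend on the formula $\rho$, which expresses $\Sigma_1$-soundness.

\begin{prob}
Is the set of formulas $A$ with $\Box \neg \rho \to A \in \LF(\PA)$ decidable?
\end{prob}

\end{document}
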